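\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{ques}{Question}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ra}{\rightarrow}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\title[Diophantine sets in function fields of complex curves]{On Diophantine sets, valuations and elementary equivalence of function fields of complex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
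\begin{document}

\begin{abstract}
Let $K$ be the function field of a complex curve. We show that a Diophantine subset of $K$ is either cofinite or has at most half the possible number of moduli in each degree, up to a constant. We prove Koll\'ar's conjecture that a Diophantine subset of $\C(t)$ containing the general polynomial of infinitely many degrees is cofinite, and we prove a converse to the Graber--Harris--Starr theorem over the single field $K$. As applications, no nontrivial valuation ring of $K$ is Diophantine, or even definable by a Boolean combination of $\exists\forall$ formulas, and no $\exists\forall\exists$ sentence characterizes $K$ among function fields of curves.
\end{abstract}
\maketitle

\noindent
Notation: $k$ is an uncountable algebraically closed field of characteristic zero, $C/k$ is a smooth projective curve of genus $g$, and $K=k(C)$. The symbols $k_0,k_1,\ldots$ denote countable algebraically closed subfields of $k$ containing a fixed field of definition of $C$, and $F_i=k_i(C)$. Thus $\Aut(k/k_i)$ acts on $K$ and fixes $F_i$. Formulas are in the language of rings and may have parameters. Varieties are geometrically integral. A variety is called rationally connected if it is geometrically birational to a smooth projective rationally connected variety. A point is rationally connected and is not uniruled.

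\section{Introduction}

\subsection{Elementary equivalence and definable valuations}
Following Duret \cite{Du}, Pierce \cite{Pi} and Pop \cite{Po}, Clark \cite{Cl} asked whether elementarily equivalent function fields must be isomorphic. For finitely generated fields the answer is now known in a strong form.

\begin{thm}[\cite{DP}]\label{DP}
Every finitely generated field of characteristic different from two is characterized among finitely generated fields by a single sentence.
\end{thm}

\noindent
The main step of the proof is to define valuations by a formula. For function fields of curves this can often be done by an existential formula.

\begin{thm}[\cite{BDD}]\label{BDD}
Let $l$ be a global field, or a large field such that $l(\sqrt{-1})$ has a separable quadratic extension. In a one-variable function field over $l$, the valuation rings containing $l$ are existentially definable.
\end{thm}

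\noindent
By an argument going back to Denef \cite{De}, such a definition also makes Hilbert's tenth problem undecidable over the function field. Neither theorem applies to $K$. It was shown recently that $\C(t)$ is unstable \cite{CFTY} and has the strict order property \cite{DF}, but these results leave the following question open.

\begin{ques}\label{Q}
a) Is a nontrivial valuation ring of $K$ definable? Is one existentially definable?\\
b) Is there a sentence which singles out $K$ among function fields of curves over $k$?
\end{ques}

\noindent
We shall give negative answers for formulas of low quantifier complexity. In particular we settle the existential case of a).

\subsection{Diophantine sets and pseudo-sections}
A subset of $K^n$ is \textbf{Diophantine} if it is defined by an existential formula. Equivalently, it is the image of $X(K)$ under a morphism of finite type $X\ra\mathbb{A}^n$. There is one evident way for such an image to be large.

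\medskip\noindent
Definition (\cite{GHMS}): A \textbf{pseudo-section} of a morphism $X\ra V$ is a subvariety of $X$ which dominates $V$ with rationally connected generic fibre.

\medskip\noindent
Rationally connected varieties over $K$ have rational points \cite{GHS}. So in the presence of a pseudo-section, all $K$-points of some dense open subset of $V$ lift to $X$. Graber, Harris, Mazur and Starr \cite{GHMS} proved a converse for proper morphisms, in which one is allowed to test with curves of every genus. For Diophantine sets the curve is fixed and the morphism need not be proper. Koll\'ar \cite{K3} proved that $\C[t]$ is not Diophantine in $\C(t)$ and proposed a much stronger statement. (See \cite{GPP} for further examples of non-Diophantine sets.)

\begin{conj}[\cite{K3}]\label{Kconj}
Let $D\subset\C(t)$ be Diophantine. Suppose that for infinitely many $n$, the set $D$ contains a nonempty Zariski open subset of the polynomials of degree $n$. Then $\C(t)\setminus D$ is finite.
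\end{conj}

\subsection{The number of moduli}
Let $z$ be a $K$-point of an $F_0$-variety. Its \textbf{number of moduli} $m(z/k_0)$ is the least transcendence degree over $k_0$ of a subfield $k'\subset k$ such that $z$ is defined over $k'(C)$.

For $n>2g$ the functions of degree $n$ on $C$ form an irreducible variety of dimension $2n+1-g$. For $P\in C(k_0)$, the space $L(nP)$ of functions with no pole other than one of order at most $n$ at $P$ has dimension $n+1-g$. We call $a\in K$ \textbf{general of degree $n$ over $k_0$} if it is a generic point over $k_0$ of one of these varieties. In that case $m(a/k_0)$ is $2n+1-g$ or $n+1-g$.

\subsection{Statement of results}
Our first result is a dichotomy for Diophantine sets.

\begin{thm}\label{size}
For every $e$ there is a number $\tau(e)<1$ with the following property. Let $D\subset K$ be defined by an existential formula in $e$ variables in all, with parameters in $F_0$. Suppose that $K\setminus D$ is infinite, and let $a\in D$.\\
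a) We have $m(a/k_0)\leq \deg a+3e+2g$.\\
b) If $a\in L(nP)$ with $P\in C(k_0)$, then $m(a/k_0)\leq\tau(e)\,n+3e+2g+1$.
\end{thm}

\begin{cor}
Conjecture \ref{Kconj} is true.
\end{cor}

\noindent
Proof: Choose $k_0$ so that $D$ and the given open sets are defined over it. Then for arbitrarily large $n$, the set $D$ contains an element of $L(n\infty)$ with $n+1$ moduli. This violates the bound in b). \qed

\medskip\noindent
The line can be replaced by any rationally connected variety.

\begin{thm}\label{hilbert}
Let $V/K$ be a rationally connected variety and $X\ra V$ a morphism of finite type. The following are equivalent:\\
i) All $K$-points of some dense open subset of $V$ lift to $X(K)$.\\
ii) $X\ra V$ has a pseudo-section.
\end{thm}

\noindent
Together these methods reach beyond existential formulas.

\begin{thm}\label{zeroone}
Let $\varphi(x)$ be an $\exists\forall$ formula in one free variable with parameters in $F_0$. There is $n_0$ such that $\varphi$ has the same truth value at all elements of $K$ which are general over $k_0$ of degree at least $n_0$.
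\end{thm}

\begin{cor}
No valuation ring $\OO\neq K$ of $K$ is definable by a Boolean combination of $\exists\forall$ formulas with parameters. In particular none is Diophantine.
\end{cor}

\noindent
Proof: Suppose $\OO$ is so definable, with parameters in $F_0$. Any $x\in k\setminus k_0$ is conjugate to $1/x$ under $\Aut(k/k_0)$, so $x\in\OO$. Hence $k\subset\OO$, and $\OO$ is the local ring of a point $P$ of $C$. Enlarge $k_0$ so that $P\in C(k_0)$, and choose another point $P'\in C(k_0)$. The general elements of $L(nP')$ lie in $\OO$ and those of $L(nP)$ do not. This contradicts Theorem \ref{zeroone}. \qed

\begin{thm}\label{sentence}
Let $\theta$ be an $\exists\forall\exists$ sentence with parameters in $K$ which is true in $K$. There are $k_0$ and $n_0$ such that $\theta$ is true in $K(\sqrt a)$ whenever $a$ is general over $k_0$ of degree at least $n_0$. In particular $\theta$ holds in function fields of curves of arbitrarily large genus.
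\end{thm}

\noindent
Remarks:\\
$\bullet$ The squares show that Theorem \ref{size}a) is sharp up to the additive constant. The bound is analogous to the square root saving for thin sets in Hilbert's irreducibility theorem \cite{Se}. Here, however, the fibres of $X$ may have any dimension.

\smallskip\noindent
$\bullet$ The field $K(\sqrt a)$ is interpreted in $K$ without quantifiers. So Theorem \ref{zeroone} implies that every $\exists\forall$ sentence has an eventually constant truth value on the function fields of very general hyperelliptic curves of growing genus.

\smallskip\noindent
$\bullet$ Theorem \ref{zeroone} applies equally to the set of functions all of whose poles have even order: compare $L(2nP)$ with $L((2n+1)P)$. Over $\Q$, Diophantine conditions forcing a square denominator are used in the recent definition of $\mathbb{Z}$ in \cite{BB}.

\smallskip\noindent
$\bullet$ We do not settle Question \ref{Q} for arbitrary formulas, or the decidability of $\C(t)$. Our arguments need transcendental constants and do not apply to $\overline{\Q}(t)$.

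\smallskip\noindent
$\bullet$ The proofs compare a count of moduli with a lower bound for a canonical degree. The lower bound must depend only on dimensions, because the subvariety of $X$ swept out by the lifts of functions of degree $n$ may change with $n$. We obtain it from the minimal model program. Proposition \ref{pencil} uses the classical Noether--Fano argument for movable boundaries, and Lemma \ref{acc} is a standard use of \cite{HMX}, as in \cite{Go}. The combs of Section 5 come from \cite{KMM} and \cite{GHS}.

\section{Counting moduli}

\subsection{Preliminaries on rational quotients}
We use the following facts in characteristic zero, from \cite{GHS}, \cite{KMM} and \cite[Chapter IV]{K1}.

\smallskip\noindent
(R1) A rationally connected variety over the function field of a curve over an algebraically closed field has a Zariski dense set of rational points. A variety which dominates a rationally connected variety with rationally connected generic fibre is rationally connected.

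\smallskip\noindent
(R2) A dominant rational map $W\dra V$ has a factorization $W\dra Z\dra V$ with two properties. The first map has rationally connected generic fibre. The second has \textbf{non-uniruled fibres}, meaning that no component of its geometric generic fibre is uniruled. The variety $Z$, the \textbf{rational quotient} of $W$ over $V$, is unique up to birational equivalence and is compatible with extension of the ground field.

\smallskip\noindent
Let $Z\dra V$ have non-uniruled fibres. We say that $Z$ \textbf{splits} over $V$ if it is birational over $V$ to a product $V\times Q$. When $V$ is rationally connected, $Q$ must be the rational quotient of $Z$ over the ground field. So in this case splitting may be checked after extending the ground field.

The \textbf{locus} over $F_0$ of a $K$-point of an $F_0$-scheme is the smallest closed $F_0$-subscheme containing it. The locus is a variety, because $F_0$ is algebraically closed in $K$. A point of a variety is \textbf{generic} if its locus is the whole variety.

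\medskip\noindent
Definition: Let $V$ be an $F_0$-variety. A generic point $a\in V(K)$ is \textbf{$e$-generic} over $k_0$ if the following holds. Whenever $W\dra V$ is a rational map of $F_0$-varieties with $\dim W\leq e$, and some generic point of $W(K)$ maps to $a$, the rational quotient of $W$ over $V$ splits over $V$.

\begin{lemma}\label{lift}
Let $V$ be an $F_0$-variety and $X\ra V$ a morphism of finite type over $F_0$, with $\dim X\leq e$.\\
a) If an $e$-generic point of $V$ lifts to $X(K)$, then $X_K\ra V_K$ has a pseudo-section.\\
b) Suppose $X_K\ra V_K$ has a pseudo-section. Then all $K$-points of a dense open subset of $V_K$ lift. Moreover, for every finite extension $K'/K$, every point of $V(K')$ which is generic over $F_0$ lifts to $X(K')$.
\end{lemma}

\noindent
Proof: a) Let $W$ be the locus of a lift, and write its rational quotient over $V$ as $V\times Q$. The lift maps to a generic point $q\in Q(K)$. The fibre of $W_K\dra Q_K$ over $q$ is a pseudo-section.

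b) By resolution of singularities and the deformation invariance of rational connectedness, the fibres of the pseudo-section are rationally connected over a dense open subset $U\subset V_K$. By (R1), every point of $U(K')$ lifts.

Now let $v\in V(K')$ be generic over $F_0$. The pseudo-section and $U$ are defined over some $F_1\supset F_0$. After applying an element of $\Aut(k/k_0)$ to them, we may assume that $k_1$ is algebraically independent over $k_0$ from a countable field of definition of $K'$ and $v$. Then $v$ is generic over $F_1$, so it lies in $U$. \qed

\subsection{Sections and their deformations}
A \textbf{model} of an $F_0$-variety $Z$ is a smooth projective $k_0$-variety $\cZ$ with a morphism to $C$ whose generic fibre is birational to $Z$. A generic point $z\in Z(K)$ gives a section of $\cZ_k\ra C$, also denoted $z$. This section is not contained in any proper closed subset defined over $k_0$. Its normal bundle is $N_z=z^*T_{\cZ/C}$, of degree $-K_{\cZ/C}\cdot z$. The number $m(z/k_0)$ is the dimension of the closure over $k_0$ of the corresponding point of the scheme of sections.

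\begin{lemma}\label{count}
Let $z$ be a generic point of an $F_0$-variety $Z$ of dimension $r$, with model $\cZ$.\\
a) We have $m(z/k_0)\leq -K_{\cZ/C}\cdot z+r$.\\
b) Let $S$ be a reduced simple normal crossings divisor on $\cZ$. If $z^{-1}(S)\subset\{P\}$ with $P\in C(k_0)$, then $m(z/k_0)\leq-(K_{\cZ/C}+S)\cdot z+r+1$.
\end{lemma}

\noindent
Proof: A derivation $\delta$ of $k/k_0$ acts on the structure sheaf of $C$, and $h\mapsto\delta(z^*h)$ is a section $\delta z$ of $N_z$. These sections form a $k$-vector space of dimension $m(z/k_0)$. They generate a subsheaf $\cN\subset N_z$, which has rank $r$ because $z$ is generic. Choosing $r$ generically independent sections embeds $\OO^r$ in $\cN$ with cokernel of length $\deg\cN$. Therefore
\[m(z/k_0)\leq h^0(\cN)\leq\deg\cN+r,\]
which gives a).

For b), let $u\in F_0$ be a uniformizer at $P$, so that $\delta u=0$. If $s$ is a local equation over $k_0$ of a component of $S$, then $z^*s=u^j\epsilon$ with $\epsilon$ a unit at $P$. Hence $\delta(z^*s)/z^*s=\delta\epsilon/\epsilon$ is regular at $P$. So $\cN$ lies in $z^*T_{\cZ}(-\log S)$. The same is true of the image of $T_C(-P)$ under $dz$. The direct sum of these two subsheaves has full rank. Comparing degrees gives
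\[\deg\cN\leq-(K_{\cZ}+S)\cdot z+2g-1=-(K_{\cZ/C}+S)\cdot z+1.\qed\]

\section{Pencils of non-uniruled varieties}

\noindent
In this section the ground field is algebraically closed of characteristic zero.

\subsection{Background on minimal models}
We follow the terminology of \cite{KM}. By \cite{BDPP}, a smooth projective variety is non-uniruled if and only if its canonical class is pseudo-effective.

Let $\pi:X\ra T$ be a surjective morphism of smooth projective varieties. Let $(X,\Delta)$ be a klt pair, where $\Delta$ is the sum of an effective and an ample $\Q$-divisor, and suppose $K_X+\Delta$ is big over $T$. By \cite{BCHM}, a minimal model program over $T$ leads to a $\Q$-factorial minimal model $X^{\min}$. There is also a relative canonical model
\[X^c=\Proj_T\ \bigoplus_{j\geq0}\pi_*\OO\big(jN(K_{X/T}+\Delta)\big),\]
where $N$ is sufficiently divisible. It is birational to $X$ and receives a crepant morphism from $X^{\min}$. We write $\Lambda=\frac1N\OO(1)=K_{X^c/T}+\Delta^c$. On a common resolution, $K_{X/T}+\Delta$ is the sum of $\Lambda$ and an effective divisor. So for a curve $z$ through the generic point of $X$,
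\begin{equation}\label{moving}
(K_{X/T}+\Delta)\cdot z\geq\Lambda\cdot z .
\end{equation}
When $T$ is a curve, $\Phi$ denotes the pullback of a point of $T$.

\begin{lemma}\label{handle}
If $T$ is a curve of genus $g$ and $\dim X=r+1$, then $\Lambda+(2r+2g)\Phi$ is nef.
\end{lemma}

\noindent
Proof: By the cone theorem \cite[3.7]{KM}, each $(K_{X^c}+\Delta^c)$-negative extremal ray is spanned by a curve on which $K_{X^c}+\Delta^c$ has degree at least $-2(r+1)$. Such a curve is not contained in a fibre, so $\Phi$ has degree at least $1$ on it. Hence $K_{X^c}+\Delta^c+2(r+1)\Phi$ is nef. \qed

\begin{cor}\label{lower}
Let $Z$ be an $F_0$-variety of dimension $r$ with model $\cZ$, and let $z\in Z(K)$ be generic. Let $(\cZ,\Delta)$ be klt, with $K_{\cZ}+\Delta$ pseudo-effective on the generic fibre over $C$. Then
\[-K_{\cZ/C}\cdot z\leq\Delta\cdot z+2r+2g.\]
In particular, if $Z$ is not uniruled then $m(z/k_0)\leq3r+2g$.
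\end{cor}

\noindent
Proof: Add a small general ample $\Q$-divisor to $\Delta$, apply (\ref{moving}) and Lemma \ref{handle}, and let the ample divisor tend to zero. For the last statement take $\Delta=0$ and use Lemma \ref{count}a). \qed

\subsection{A gap for the canonical class}
Over $\PP^1$, the canonical class exceeds its obvious lower bound by a whole fibre unless the family is constant. This gap does not depend on the family.

\begin{prop}\label{pencil}
Let $X\ra\PP^1$ be a surjective morphism with non-uniruled fibres, with $X$ smooth and projective. Let $A$ be an ample $\Q$-divisor class, and form $X^c$ and $\Lambda$ with $\Delta\sim_\Q A$. Then one of the following holds:\\
i) $\Lambda-\Phi$ is nef.\\
ii) $X^c\cong Y\times\PP^1$ over $\PP^1$ for some $Y$, and $\Lambda$ is nef.
\end{prop}

\noindent
Proof: Represent $A$ by a small multiple of a general member $A_0$ of a very ample linear system. We use the same letters for divisors and their strict transforms. Since $A_0$ moves, it is never contracted by the minimal model program.

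Every divisor $E$ over $X$ which is not a component of $A_0$ has discrepancy $a(E;X,A)\geq0$, with strict inequality if $E$ is exceptional. Discrepancies do not decrease under steps of the $(K+A)$-program, and those of contracted divisors increase \cite[3.38]{KM}. So all varieties reached by such steps are $\Q$-factorial and terminal. In particular they are smooth in codimension two.

Suppose i) fails. Then $K+A+\Phi$ is not nef on $X^{\min}$. Since $\Phi$ is nef, there is a $(K+A)$-negative extremal ray $R$ with
\[(K+A+\Phi)\cdot R<0.\]
As $K+A$ is nef over $\PP^1$, we have $\Phi\cdot R>0$. So the fibres of the contraction $\phi$ of $R$ are finite over $\PP^1$.

We claim that $\phi$ is not birational. Otherwise, let $X^{\min}\dra X^+$ be the divisorial contraction or the flip. The general members of the pencil $|\Phi|$ acquire a common point on $X^+$. Indeed, in the first case they all meet a contracted curve, and in the second they are negative on a flipped curve and so contain it. Two general members are $\Q$-Cartier and have no common component. Hence the base locus has a component $\Sigma$ of codimension two.

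The variety $X^+$ is generically smooth along $\Sigma$. Let $E$ be the divisor obtained by blowing up $\Sigma$. A general member $\Phi_1$ of the pencil contains $\Sigma$, so
\[a(E;X^+,A+\Phi_1)\leq0.\]
On $X^{\min}$ the pencil is free, so $\Phi_1$ does not contain the centre of $E$. Thus
\[a(E;X^{\min},A+\Phi_1)=a(E;X^{\min},A)\geq0.\]
But the step is $(K+A+\Phi_1)$-negative, and it is not an isomorphism at the generic point of $\Sigma$. By \cite[3.38]{KM} the first discrepancy is strictly larger than the second. This contradiction proves the claim.

So $\phi:X^{\min}\ra Q$ has as general fibre a curve $\ell\cong\PP^1$. From $-2+A\cdot\ell+\Phi\cdot\ell<0$ we get $\Phi\cdot\ell=1$. The morphism $X^{\min}\ra Q\times\PP^1$ is then finite and birational, hence an isomorphism. On this product, $\Lambda$ is the sum of a semiample class pulled back from $Q$ and the class $(A\cdot\ell)\Phi$, with $A\cdot\ell\geq0$. Passing to the canonical model over $\PP^1$ gives ii). \qed

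\medskip\noindent
For polynomials we shall need a logarithmic version, which rests on the next lemma.

\begin{lemma}\label{acc}
For every $e$ there is a positive rational number $\tau(e)<1$ with the following property. Let $X$ be smooth and projective of dimension at most $e$, and let $\Delta$ be a reduced simple normal crossings divisor on $X$. If $K_X+\tau_0\Delta$ is pseudo-effective for some $\tau_0<1$, then so is $K_X+\tau(e)\Delta$.
\end{lemma}

\noindent
Proof: Let $t<1$ be a positive rational number such that $K_X+t\Delta$ is not pseudo-effective. We bound $t$ away from $1$ in terms of $e$.

By \cite[1.3.3]{BCHM}, a $(K_X+t\Delta)$-program ends with a Mori fibre space. Let $G$ be its general fibre. Then $(G,t\Delta_G)$ is klt and $K_G+t\Delta_G$ is anti-ample. The class $K_G+\tau_0\Delta_G$ is nef, because pseudo-effectivity is preserved and the relative Picard number is one. Hence $\Delta_G\neq0$, and $K_G+t'\Delta_G\equiv0$ for some $t'$ with $t<t'<1$.

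Log canonical thresholds of reduced divisors in bounded dimension satisfy the ascending chain condition \cite[Theorem 1.1]{HMX}. So if $t$ is close enough to $1$, then $(G,\Delta_G)$ is log canonical, and hence so is $(G,t'\Delta_G)$. The coefficients of numerically trivial log canonical pairs of bounded dimension cannot form a strictly increasing sequence \cite[Theorem 1.5]{HMX}. So $t'$, and with it $t$, is bounded away from $1$. \qed

\begin{cor}\label{gap}
Let $x:X\ra\PP^1$ be as in Proposition \ref{pencil}, with $\dim X\leq e$, and suppose that $X$ does not split over $\PP^1$.\\
a) $K_X+\Phi$ is pseudo-effective.\\
b) If $S=(x^*\infty)_{\rm red}$ has simple normal crossings, then $K_X+\tau(e)(S+\Phi)$ is pseudo-effective.
\end{cor}

\noindent
Proof: Case i) of Proposition \ref{pencil} holds for every $A$. So $K_X+A+\Phi$ is pseudo-effective, and letting $A$ tend to zero gives a). Let $\mu$ be the largest multiplicity in $x^*\infty$. By a), $K_X+\frac{\mu}{\mu+1}(S+\Phi)$ is pseudo-effective. Now represent $\Phi$ by a general fibre and apply Lemma \ref{acc}. \qed

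\section{The projective line}

\subsection{The proof of Theorem \ref{size}}

\begin{prop}\label{line}
Suppose that $a\in K$ violates one of the inequalities in Theorem \ref{size}. Then $a$ is an $e$-generic point of $\PP^1$ over $k_0$.
\end{prop}

\noindent
Proof: Since $m(a/k_0)>0$, the point $a$ is generic. Suppose it is not $e$-generic. Then there is an $F_0$-variety $Z$ of dimension $r\leq e$ with a non-split map to $\PP^1$ having non-uniruled fibres, and a generic point $z\in Z(K)$ above $a$. Note that $m(a/k_0)\leq m(z/k_0)$.

Choose a model $\cZ$ on which the map is a morphism $x:\cZ\ra\PP^1$ and on which $S=(x^*\infty)_{\rm red}$ has simple normal crossings. Let $\Phi_1,\Phi_2$ be general fibres of $x$, so that $\Phi_i\cdot z=\deg a$.

By Corollary \ref{gap}a), we may apply Corollary \ref{lower} with $\Delta=\frac12(\Phi_1+\Phi_2)$. Combined with Lemma \ref{count}a), this gives
\[m(z/k_0)\leq\deg a+3r+2g.\]

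Now let $a\in L(nP)$ with $P\in C(k_0)$, so that $z^{-1}(S)\subset\{P\}$. Put $\tau=\tau(e)$. By Corollary \ref{gap}b), we may take $\Delta=\tau(S+\Phi_1)$. Since $S\cdot z\geq0$, we get
\[-(K_{\cZ/C}+S)\cdot z\leq-(K_{\cZ/C}+\tau S)\cdot z\leq\tau n+2r+2g.\]
By Lemma \ref{count}b), $m(z/k_0)\leq\tau n+3r+2g+1$. So $a$ satisfies both inequalities, contrary to assumption. \qed

\medskip\noindent
Proof of Theorem \ref{size}: The quantifier-free part of the formula defines a constructible subset of $\mathbb{A}^e$ over $F_0$. Writing it as a disjoint union of locally closed sets exhibits $D$ as the image of $X(K)$, with $\dim X\leq e$. If some $a\in D$ violates one of the inequalities, then Proposition \ref{line} and Lemma \ref{lift} show that $D$ is cofinite. \qed

\subsection{Adjoining constants}
The next lemma says that, after adjoining constants, every tuple is governed by a rationally connected variety over a general element.

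\begin{lemma}\label{stable}
For every $e$ there is $n_0$ with the following property. Let $a$ be general over $k_0$ of degree at least $n_0$, and let $b\in K^{e-1}$. Then there is $k_1\supset k_0$ such that the locus of $(a,b)$ over $F_1$ dominates the $a$-line with rationally connected generic fibre.
\end{lemma}

\noindent
Proof: Put $s=e(3e+2g)$. If $k_1/k_0$ has transcendence degree at most $s$, then $m(a/k_1)\geq m(a/k_0)-s$. By Proposition \ref{line}, for $n_0$ large the element $a$ is $e$-generic over every such $k_1$.

Start with $k_1=k_0$, and let $W$ be the locus of $(a,b)$ over $F_1$. Its rational quotient over the line is $\PP^1\times Q$, with $Q$ not uniruled. If $Q$ is a point, we are done. Otherwise let $q\in Q(K)$ be the image of $(a,b)$. By Corollary \ref{lower}, $q$ becomes defined after an extension of $k_1$ of transcendence degree at most $3e+2g$. Over the larger field, the locus of $(a,b)$ lies in the fibre over $q$, so its dimension has dropped. The process therefore stops after at most $e$ steps. \qed

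\section{Rationally connected varieties}

\subsection{Preliminaries on families of curves}
A morphism of schemes is \textbf{regular} if it is flat with geometrically regular fibres. If a family of curves has a smooth evaluation map, then its geometric generic member is a regular morphism to the target. Base change along a regular morphism preserves regularity of schemes. It also commutes with relative canonical classes and direct images, and hence with relative canonical models.

Call a section of a model \textbf{free} if its normal bundle is globally generated and has $H^1=0$. Call it \textbf{generic free} over $k_0$ if it is also a generic point over $k_0$ of the scheme of sections. A generic free section $a$ is a regular morphism, and $m(a/k_0)=\chi(N_a)$. A model of a rationally connected variety has free sections (\cite{GHS}, \cite[IV.6.10]{K1}).

An element which is general of degree $n$ over $k_0$ is a generic free section of a model of $\PP^1$. The model is $\PP^1\times C$ or $\PP(\OO\oplus\OO(nP))$, according to the type of the element.

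We shall use the following theorem of Koll\'ar \cite[Theorem 1.1]{K2}. If $U$ is a dense open subset of a smooth projective rationally connected variety $V$ over an algebraically closed field of characteristic zero, then there is a very free curve $\rho:\PP^1\ra V$ such that $\pi_1(\rho^{-1}U)\ra\pi_1(U)$ is surjective.

\begin{lemma}\label{test}
Let $V$ be a smooth projective rationally connected variety of positive dimension over an algebraically closed field $\Omega$ of characteristic zero. There are two irreducible components $M_1,M_2$ of the space of very free curves on $V$ with the following property. If the geometric generic members of both $M_1$ and $M_2$ lift to an irreducible finite cover $V'\ra V$, then the cover has degree one.
\end{lemma}

\noindent
Proof: Take any $M_1$. Let $\Omega_1$ be an algebraic closure of $\Omega(M_1)$. The generic member $\rho$ embeds $\Omega(V)$ in $\Omega_1(u)$. Let $L^*$ be the algebraic closure of $\Omega(V)$ in $\Omega_1(u)$. Then $\rho$ lifts to $V'$ exactly when $\Omega(V')$ embeds in $L^*$ over $\Omega(V)$.

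We claim that $L^*/\Omega(V)$ is finite. Let $\Omega_0\subset\Omega_1$ be the algebraic closure of the field of definition of the generic point $\rho(0)$. Put $\kappa=\Omega_0\cdot\Omega(M_1)$, a finitely generated extension of $\Omega_0$. Let $L\subset L^*$ be finite over $\Omega(V)$. The corresponding cover is \'etale over $\rho(0)$, so the lift of $\rho$ is determined by its value at $0$, which is an $\Omega_0$-point. Hence the lift is defined over $\kappa$, and $L\subset\kappa(u)$.

Since $\rho$ is very free, $(\rho(0),\rho(u))$ is a generic point of $V\times V$. So $\Omega_0$ and $L$ are linearly disjoint over $\Omega$, and $[L:\Omega(V)]=[\Omega_0L:\Omega_0(V)]$. The right side is at most the degree of the algebraic closure of $\Omega_0(V)$ in $\kappa(u)$. This degree is finite and independent of $L$, which proves the claim.

Let $U\subset V$ be a dense open subset over which $L^*$ is \'etale. Take the curve given by Koll\'ar's theorem for $U$, and let $M_2$ be its component. This curve lifts to no nontrivial subcover of $L^*$. Lifts to a finite cover specialize, so the same holds for the generic member of $M_2$. \qed

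\subsection{The proof of Theorem \ref{hilbert}}
We construct $e$-generic points in a relative setting, which will be needed in Section 6.

\begin{prop}\label{exist}
Let $V\dra B$ be a dominant rational map of $F_0$-varieties with rationally connected generic fibre. Let $a\in B(K)$ be $e$-generic over $k_0$, and suppose that $a$ is a generic free section of a model $\cB$ of $B$. Then some $e$-generic point $b\in V(K)$ maps to $a$.
\end{prop}

\noindent
Proof: We may assume $\dim V>\dim B$. Choose a model $\cV$ of $V$ with a morphism to $\cB$. Let $k_1$ be the algebraic closure in $k$ of the field of definition of $a$ over $k_0$. Since $a:C_{k_1}\ra\cB$ is regular, $\cV_a=\cV\times_{\cB}C_{k_1}$ is a smooth projective $k_1$-variety, and $\cV_a\ra\cV$ is regular. Let $\Omega$ be an algebraic closure of $F_1$. It contains $F_0(B)$ by means of $a$. The geometric generic fibre $V_\Omega$ of $\cV_a\ra C$ is rationally connected, and we choose families $M_1,M_2$ on it as in Lemma \ref{test}. Fix an integer
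\[n>(g+3)e+2g+1.\]

\noindent
Step 1: The choice of $b$. Over a large algebraically closed field $\kappa\supset k_1$, form a comb in $\cV_a$ as follows. The handle is a generic free section over $k_1$. At $2n$ independent generic points of the handle attach teeth lying in fibres, $n$ from $M_1$ and $n$ from $M_2$. Choose each tooth generically among the members of its family through the attaching point. The attaching points are generic points of $\cV_a$, so every tooth is a generic member of its family. Thus each component of the comb is a regular morphism to $\cV_a$, and hence to $\cV$.

Let $\cC$ be the blowup of $C\times\Spec\kappa[[s]]$ at the $2n$ attaching points of the closed fibre. Its closed fibre is the source of the comb. The pullback of $T_{\cV_a/C}$ to the comb has $H^1=0$, since the handle and the teeth are free. So the comb extends to a morphism $\cC\ra\cV_a$ over $C$, whose generic fibre is a section.

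Take an irreducible component of the scheme of sections of $\cV_a$ containing this section. Let $b$ be a $k$-point of the component which is generic over $k_1$. Then $b$ specializes to the comb, so it is a generic point of $V$ over $F_0$, and it lies above $a$.

To show that $b$ is $e$-generic, let $Z\dra V$ have non-uniruled fibres, with $\dim Z\leq e$, and let $z\in Z(K)$ be a generic point above $b$. We must show that $Z$ splits over $V$. Choose a model $\cZ$ with a morphism to $\cV$.

\medskip\noindent
Step 2: An upper bound. The component in Step 1 has dimension at least the Euler characteristic of the normal bundle of $b$ in $\cV_a$. Adding $m(a/k_0)=\chi(N_a)$, we obtain
\[m(z/k_0)\geq m(b/k_0)\geq-K_{\cV/C}\cdot b+(1-g)\dim V.\]
Comparison with Lemma \ref{count}a) gives
\begin{equation}\label{upper}
K_{\cZ/\cV}\cdot z\leq(g+1)e.
\end{equation}

\noindent
Step 3: The fibres of $\cZ\ra\cV$ are connected. The algebraic closure of $F_0(B)$ in $F_0(Z)$ defines a finite cover of $B$ with a generic point above $a$. Since $a$ is $e$-generic, this cover splits. As it is geometrically integral, it has degree one. So the generic fibre of $Z$ over $B$ is geometrically integral. We write $Z_\Omega$ for its base change to $\Omega$.

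Let $\cV'\ra\cV$ be the finite part of the Stein factorization of $\cZ\ra\cV$. It induces an irreducible cover of $V_\Omega$. The section $b$ lifts to $\cV'$, so by specialization every tooth lifts. By Lemma \ref{test}, $\cV'=\cV$.

\medskip\noindent
Step 4: The family is constant along the teeth. Choose an ample $\Q$-divisor $A$ on $\cZ$ with $A\cdot z<1$. Let $\cZ^c\ra\cV$ be the relative canonical model for $K_{\cZ/\cV}+A$, with its class $\Lambda$. Over each component of the comb, $\cZ$ pulls back to a smooth variety with non-uniruled fibres, and $(\cZ^c,\Lambda)$ pulls back to its relative canonical model.

Over the handle, $\Lambda+(2e+2g)\Phi$ is nef by Lemma \ref{handle}. Over each tooth, $\Lambda$ is nef by Proposition \ref{pencil}. Suppose that case i) of that proposition holds for the generic member of $M_1$ or of $M_2$. Then $\Lambda-\Phi$ is nef over $n$ of the teeth.

Choose a line bundle $H$ on $\cC$ of degree $2e+2g$ on the handle, $-1$ on these $n$ teeth, and $0$ on the other teeth. Then $\Lambda+H$ is nef on the closed fibre of $\cZ^c\times_{\cV}\cC\ra\Spec\kappa[[s]]$. Nefness passes from a fibre to any more generic fibre, because ampleness is an open condition. So $\Lambda+(2e+2g-n)\Phi$ is nef on the pullback of $\cZ^c$ by $b$. Evaluating on $z$ and using (\ref{moving}) and (\ref{upper}), we find
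\[n-2e-2g\leq\Lambda\cdot z\leq(K_{\cZ/\cV}+A)\cdot z<(g+1)e+1.\]
This contradicts the choice of $n$. Hence case ii) holds for both families. That is, along their generic members, $(\cZ^c,N\Lambda)$ is a constant family of polarized varieties.

\medskip\noindent
Step 5: The splitting. The generic member of $M_1$ joins two independent generic points of $V_\Omega$, so the polarized fibres over these points are isomorphic. Specializing one of the two points, we find a polarized variety $(Y,L)$ over $\Omega$ which becomes isomorphic to the geometric generic fibre of $\cZ^c$ over $V_\Omega$.

The group $\Aut(Y,L)$ is linear algebraic and $Y$ is not uniruled, so this group is finite. The isomorphisms from $(Y,L)$ to the generic fibre therefore form a torsor over $\Omega(V_\Omega)$ under a finite constant group. By Step 4, the torsor becomes trivial on the generic members of $M_1$ and $M_2$. So these members lift to every component of the torsor, and by Lemma \ref{test} the torsor is trivial. Thus $Z_\Omega$ splits over $V_\Omega$.

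As noted in Section 2.1, the splitting descends to $F_0(B)$. So $Z$ is birational over $V$ to $V\times_BQ$, where $Q\dra B$ has non-uniruled fibres and $\dim Q\leq e$. The image of $z$ is a generic point of $Q$ above $a$. Since $a$ is $e$-generic, $Q$ splits over $B$. Hence $Z$ splits over $V$. \qed

\medskip\noindent
Proof of Theorem \ref{hilbert}: That ii) implies i) is Lemma \ref{lift}b). Assume i), and choose $k_0$ so that $X\ra V$ and the open subset are defined over $F_0$. Apply Proposition \ref{exist} with $B=\Spec F_0$, $\cB=C$ and $e\geq\dim X$. The resulting $e$-generic point lies in the open subset, so it lifts to $X(K)$. By Lemma \ref{lift}a), there is a pseudo-section. \qed

\section{Formulas and sentences}

\subsection{The proof of Theorem \ref{zeroone}}
Write $\varphi(x)$ as $\exists y\,\forall w\,\psi(x,y,w)$, with $\psi$ quantifier-free, and let $e$ be the total number of variables. Choose $n_0>2g$ so large that Lemma \ref{stable} applies and that, by Proposition \ref{line}, general elements of degree at least $n_0$ are $e$-generic. This choice depends only on $e$ and $g$.

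Let $a$ and $a'$ be general over $k_0$ of degrees at least $n_0$, and suppose that $\varphi(a)$ holds, with witness $b$. By symmetry it is enough to prove $\varphi(a')$.

By Lemma \ref{stable}, there is $k_1$ such that the locus $V$ of $(a,b)$ over $F_1$ has rationally connected generic fibre over the line. The group $\Aut(k/k_0)$ preserves the truth of $\varphi$, so we may replace $a'$ by a conjugate which is general over $k_1$. Proposition \ref{exist}, applied over $k_1$, gives an $e$-generic point $(a',b')\in V(K)$.

Let $X\ra V$ be the disjoint union of locally closed sets which make up the constructible set
\[\{(x,y,w):(x,y)\in V \text{ and } \neg\psi(x,y,w)\}.\]
Suppose $(a',b')$ lifts to $X(K)$. Then $X$ has a pseudo-section by Lemma \ref{lift}a). By Lemma \ref{lift}b), the generic point $(a,b)$ also lifts, which contradicts the choice of $b$. So $(a',b')$ does not lift, and $b'$ is a witness for $\varphi(a')$. \qed

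\subsection{The proof of Theorem \ref{sentence}}
Choose witnesses in $K$ for the outer existential quantifiers, and choose $k_0$ so that they and the parameters lie in $F_0$. It is enough to treat a sentence $\forall y\,\exists w\,\psi(y,w)$ with $\psi$ quantifier-free and parameters in $F_0$. Let $j$ be the length of $y$, and take $n_0$ as in Lemma \ref{stable} for $e=2j+1$.

Let $a$ be general over $k_0$ of degree at least $n_0$, and put $K'=K(\sqrt a)$. Given $c\in(K')^j$, write $c=c_0+c_1\sqrt a$ with $c_0,c_1\in K^j$. By Lemma \ref{stable}, there is $k_1$ such that the locus $W$ of $(a,c_0,c_1)$ over $F_1$ has rationally connected generic fibre over the $a$-line. The base change of $W$ to the $\sqrt a$-line is rationally connected by (R1). It dominates the locus $V$ of $c$ over $F_1$. So $V$ is a rationally connected variety, and $c\in V(K')$ is generic over $F_1$.

Let $X\ra V$ be defined by $\psi$, as in the previous proof. Since the sentence holds in $K$, every point of $V(K)$ lifts to $X(K)$. By Theorem \ref{hilbert}, $X_K\ra V_K$ has a pseudo-section. By Lemma \ref{lift}b), $c$ lifts to $X(K')$. Hence the sentence holds in $K'$.

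Finally, a general element of large degree $n$ has $n$ simple zeros. So the genus of $K'$ tends to infinity with $n$. \qed

\end{document}
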